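\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\LL}{\Lambda}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\zz}{\mathfrak{z}_\infty}
\newcommand{\Fi}{\mathrm{F}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\HIw}[1]{\tilde{H}^{#1}_{f,\mathrm{Iw}}(K_\infty,\TT)}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
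\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Fr}{Fr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Athm}{Theorem}
\renewcommand{\theAthm}{A.\arabic{Athm}}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{hypo}[thm]{Hypothesis}

\begin{document}
\title{Howard's main conjecture for big Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Howard's two-variable main conjecture for the big Heegner points attached to a Hida family and an imaginary quadratic field $K$. We assume that $p\geq5$, that the primes dividing the tame level split in $K$, and that the residual representation is absolutely irreducible over $K$. The prime $p$ may split, remain inert or ramify in $K$. There is no condition on Tamagawa factors, exceptional zeros, the class number of $K$ or the regularity of the Hecke algebra. As a consequence, the big Heegner point Kolyvagin system of B\"uy\"ukboduk is primitive.
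\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove the main conjecture that Howard \cite[Conjecture 3.3.1]{How07} formulated for his big Heegner points. B\"uy\"ukboduk \cite{Buy} turned these classes into a Kolyvagin system and deduced one divisibility. He predicted that his system is primitive and that his bound is sharp. We confirm both predictions, and we show that the equality needs neither of the two local hypotheses on which his descent rests. We first fix some notation.

Let $N$ be a positive integer and $p\nmid 6N$ a prime. Let $f\in S_k(\Gamma_0(Np),\omega^j)$ be an ordinary $p$-stabilized newform of tame conductor $N$, with absolutely irreducible residual representation. Write $(\RR,\fm)$ for the branch of the Hida family through $f$. Let $\TT$ be the self-dual twist of its Galois representation by $\Theta^{-1}$, where $\Theta$ is either of the two critical characters \cite[Definition 2.1.3]{How07}, and put $\Tb=\TT/\fm\TT$. The two characters of $G_{\QQ_p}$ occurring in $\Tb$ are distinct, since their product $\omega$ is not a square. Hence $\TT$ is free of rank two, and it has a $G_{\QQ_p}$-stable filtration with free graded pieces $\Fi^\pm\TT$ of rank one.

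Let $K$ be an imaginary quadratic field.

\begin{hypo}\label{hyp}
(i) Every prime dividing $N$ splits in $K$.

(ii) The restriction of $\Tb$ to $G_K$ is absolutely irreducible.
\end{hypo}

Given (i), condition (ii) can fail only for $K=\QQ(\sqrt{-p})$. Let $H_c$ be the ring class field of conductor $c$, let $K_\infty/K$ be the anticyclotomic $\ZZ_p$-extension, and put $\Gamma=\Gal(K_\infty/K)$ and $R_\infty=\RR[[\Gamma]]$. Howard's classes $U_p^{-m}\mathfrak{X}_{p^{m+1}}\in H^1(H_{p^{m+1}},\TT)$ are norm compatible. Their corestriction to $K_\infty$ is an element
$$\zz\in\HIw1$$
of Nekov\'a\v{r}'s extended Selmer group. For a finitely generated torsion $R_\infty$-module $Y$ we write $\ch(Y)$ for the formal product $\prod_\fP\fP^{\len Y_\fP}$ over the primes of height one. It is the usual characteristic ideal when $R_\infty$ is regular.

\begin{Athm}[See Theorem \ref{thm:main}]\label{A1}
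Assume Hypothesis \ref{hyp}. Then $\HIw1$ and $\HIw2$ have rank one over $R_\infty$, and
$$\ch\left(\HIw2_\tors\right)=\ch\left(\HIw1/R_\infty\zz\right)^2.$$
The two modules in this formula are finitely generated over $\RR$.
\end{Athm}

We deduce this from an equality of ideals which also sees the primes of higher height. In \S\ref{sec:complex} we define a Selmer complex $C(R_\infty)=[R_\infty^r\to R_\infty^r]$, which differs from Nekov\'a\v{r}'s only at the primes dividing $N$. Its first cohomology contains $\EE\zz$, where $\EE$ is an explicit product of Euler factors. Let $I(\EE\zz)$ be the ideal generated by the coordinates of this vector.

\begin{Athm}[See Theorem \ref{thm:fitt}]\label{A2}
Assume Hypothesis \ref{hyp}. Then
$$I(\EE\zz)^2=\Fitt_1 H^2(C(R_\infty)).$$
\end{Athm}

Both sides commute with base change, so the equality passes to every specialization of $R_\infty$.

The descent in \cite{Buy} uses two further hypotheses. The first, \textbf{H.stz}, asks that $H^0(K_v,\Fi^-\Tb)=0$ for $v\mid p$. The second, \textbf{H.Tam}, asks that $p\nmid\prod_{\ell\mid N}(\ell^2-1)$ and that one member of the family have Tamagawa factors prime to $p$. That paper also takes the family to be Steinberg at the primes dividing $N$ and the class number of $K$ to be prime to $p$.

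\begin{Athm}[See Theorem \ref{thm:prim}]\label{A3}
Assume Hypothesis \ref{hyp} and the hypotheses of \cite[Theorem A.1]{Buy}. Then the Kolyvagin system $\pmb\kappa$ constructed there is non-zero modulo the maximal ideal of $R_\infty$.
\end{Athm}

For regular $R_\infty$, Fouquet \cite{Fou} showed that the left side in Theorem \ref{A1} divides the right side up to a factor from $\RR$. B\"uy\"ukboduk \cite[Theorem A.3]{Buy} removed that factor under the hypotheses just listed, and his method was extended in \cite{Zer,MZ}. Castella and Wan \cite{CW} obtained cases of the equality for $p$ split in $K$, in a quaternionic setting and under ramification hypotheses on $\Tb$. For a single form, equalities are proved under various hypotheses in \cite{BCK,BCS,LPV}. Lei and Neamti \cite{LN} prove one divisibility for weight two forms with nebentype of conductor $p$, for every splitting type of $p$. We do not treat Shimura curves here, nor primes that divide both $N$ and the discriminant of $K$.

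We work with the members $g$ of weight two and wildly ramified nebentype, which have no exceptional zeros. In \S\S\ref{sec:mu}--\ref{sec:descent} we show that the ratio of the two sides of the main conjecture for $g$ is an integral power series $\delta(g,K)$. The methods are those of Cornut, Vatsal, Howard and Mazur--Rubin \cite{Cor,Vat,How04,MR}; see \cite{CS} for a related formulation by determinants. It remains to prove that $\delta(g,K)$ is a unit. This takes three steps.

\begin{itemize}
\item As in \cite{GV,EPW}, the question is unchanged when $g$ is replaced by a congruent form. We find a congruent form for which finitely many given quadratic twists have Selmer rank at most one (\S\ref{sec:cong}). Lowering Selmer ranks by raising the level is an idea of W.~Zhang \cite{Zha}, carried out with deep congruences by Sweeting \cite{Swe}. We use a Fitting ideal over the Hecke algebra, so that no large image hypothesis is needed.
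\item The element $\delta$ is a unit for certain auxiliary fields in which $p$ splits (\S\ref{sec:split}). Here we use a lower bound for Selmer groups, Theorem \ref{thm:WX}. It is derived from the work of Wan \cite{Wan} in a recent preprint of Xu \cite{Xu}, following \cite{BCS}. All three of our theorems depend on it.
\item We apply the Gross--Zagier formula over $K$, over two auxiliary fields and over a fourth field (\S\ref{sec:GZ}). The $L$-values, periods and Tate--Shafarevich groups cancel. What remains says that a product of two constant terms, one of which is that of $\delta(g,K)$, is a unit. Jetchev, Skinner and Wan \cite{JSW} also play several auxiliary fields against each other. This step is what allows $p$ to be inert or ramified.
\end{itemize}

\subsection{Notation and conventions}
We fix embeddings of $\overline\QQ$ in $\mathbb{C}$ and in $\overline\QQ_p$, and write $\tau$ for complex conjugation. The valuation $v_p$ satisfies $v_p(p)=1$. The ring $\oo$ is the ring of integers of a finite extension of $\QQ_p$, which we enlarge when necessary. Its residue field is $\mathbb F$, and $\LL=\oo[[\Gamma]]$. The letter $\varpi$ denotes a uniformizer of the discrete valuation ring under discussion. If $z$ is a non-zero vector in the span of a lattice $Y$, then $\ind(z)$ is the largest integer $i$ with $z\in\varpi^iY$.

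Frobenius elements are arithmetic, and $\epsilon_d$ is the character of $\QQ(\sqrt d)$. In each imaginary quadratic field we fix a prime $\fl$ above every split prime $\ell\neq p$; for $\ell\mid N$ it is the one used to define $\zz$. Until \S\ref{sec:GZ}, the field $K$ is allowed to vary.

\section{Members of weight two and their Heegner classes}

\subsection{Wild forms}
Let $X(M,s)$ be the compactified modular curve classifying triples $(E,C,P)$, with $C$ cyclic of order $M$ and $P$ a point of order $p^s$. Hecke operators act on its Jacobian $J(M,s)$ by Albanese functoriality.

\begin{define}
A \emph{wild form} $g$ consists of a Dirichlet character $\theta$ of conductor $p^s$, with $s\geq2$, and a $p$-ordinary newform $\sum a_nq^n$ of weight two, level $Mp^s$ and nebentype $\theta^2$. We require that $p\nmid M$ and that the residual representation be absolutely irreducible.
\end{define}

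There is a Hecke and Galois equivariant surjection
$$\varphi:T_pJ(M,s)\otimes\oo\longrightarrow T_g$$
onto a lattice in the representation attached to $g$. Put $T=T_g\otimes\theta^{-1}$, $V=T[1/p]$ and $t_\ell=a_\ell\theta(\ell)^{-1}$. Then $\det T=\oo(1)$. The character $\Fi^-T\otimes\theta$ is unramified with Frobenius eigenvalue $a_p$, and $|a_p|=\sqrt p$. Since $V$ comes from an abelian variety, all its cohomology over an $\ell$-adic field vanishes for $\ell\neq p$.

The arithmetic primes of $\RR$ of weight two with non-trivial wild character give infinitely many wild forms, with $\theta$ and $T$ the specializations of $\Theta$ and $\TT$. We call them the \emph{wild members} of the family.

\begin{define}
A \emph{datum} $(g,K,\chi)$ consists of a wild form $g$, an imaginary quadratic field $K$, and a genus character $\chi=\epsilon_d|_{G_K}$, possibly trivial. We require that the primes dividing $M$ split in $K$ and that $T/\varpi T$ be absolutely irreducible over $K$. We put $T_\chi=T\otimes\epsilon_d$ and $\mathbf T=T_\chi\otimes\LL$, where $G_K$ acts on $\LL$ by the inverse of the tautological character.
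\end{define}

The primes above $p$, and those split in $K/\QQ$, have open decomposition groups in $\Gamma$.

\begin{lemma}\label{lem:basic}
{\upshape(i)} Some element of $G_K$ acts on $T_\chi$ by a scalar which is not $1$ modulo $\varpi$.

{\upshape(ii)} For a place $w\mid p$ of $K_\infty$, both characters $\Fi^\pm T_\chi$ are non-trivial on $G_{K_{\infty,w}}$.
\end{lemma}

\begin{proof}
(i) Suppose that the residual image of $G_K$ contains no scalar other than $1$. It then contains no Klein four-group. By Dickson's classification it is dihedral, so its determinant $\omega|_{G_K}$ has order two. This is false for $p\geq 5$ and $K$ imaginary. Thus some element acts residually by a non-trivial scalar, and a limit of its powers acts by the Teichm\"uller lift.

(ii) If $p$ is not split, then $p$ is a universal norm from $K_{\infty,w}$. If $p$ splits and $\beta$ generates a power of the prime below $w$, then $\beta/\bar\beta$ is a universal norm. On these elements both characters take algebraic values of absolute value different from $1$, because $|a_p|=\sqrt p$.
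\end{proof}

\subsection{Heegner classes}
Write $\oo_K=\ZZ[\vartheta]$ and $\oo_c=\ZZ[c\vartheta]$. Let $\mathfrak M$ be the ideal of norm $M$ composed of the primes $\fl$. Let $c=np^m$, where $m\geq s$ and $n$ is a square-free product of inert primes other than $p$. Howard's point
$$x_c=\left(\mathbb C/\oo_c,\ (\mathbb C/\oo_c)[\mathfrak M\cap\oo_c],\ c\vartheta/p^s\right)\in X(M,s)$$
is defined over $H_c(\mu_{p^s})$. Take the Kummer class of $x_c$ minus a rational cusp, and apply $\theta(n)^{-1}\varphi$. The result descends to a class $y_c\in H^1(H_c,T)$. By \cite[\S\S2.2--2.4]{How07}:
\begin{itemize}
\item[(E1)] $\mathrm{cor}\,y_{cp}=a_py_c$, and $\mathrm{cor}\,y_{c\ell}=t_\ell y_c$ for inert $\ell\nmid c$;
\item[(E2)] $y_{c\ell}$ and $\Fr_\ell y_c$ have the same localization at every place above such an $\ell$;
\item[(E3)] $y_c$ is unramified away from $p$, and its image in the cohomology of $\Fi^-T$ vanishes at the places above $p$.
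\end{itemize}
No multiplier is needed in (E3), because $y_c$ is a universal norm and the primes dividing $Mp$ are finitely decomposed in $K_\infty$.

Apply Shapiro's lemma to the system $(a_p^{-m}y_{p^m})_m$, and then the map
\begin{equation}\label{eq:push}
\oo[[\Gal(H_{p^\infty}/K)]]\longrightarrow\LL,\qquad\sigma\mapsto\chi(\sigma)\,\sigma|_{K_\infty}.
\end{equation}
We obtain a class $z\in H^1(K,\mathbf T)$. For a wild member of the family and $\chi=1$, it is the specialization of $\zz$ up to a unit.

For a finite set $\Sigma$ of split primes other than $p$, put $\EE_\Sigma=\prod_{\ell\in\Sigma}\EE_\ell$, where
$$\EE_\ell=\det\left(1-\Fr_\fl^{-1}\mid\mathbf T^{I_\fl}\right)=1-t_\ell\ell^{-1}\gamma_\fl+1_M(\ell)\ell^{-1}\gamma_\fl^2.$$
Here $\gamma_\fl$ is the image of $\Fr_\fl$ under \eqref{eq:push}, and $1_M$ is the trivial character modulo $M$. The element $\EE_\ell$ is non-zero modulo $\varpi$. It kills $H^1(K_\fl,\mathbf T)=\mathbf T^{I_\fl}/(\Fr_\fl-1)$.

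Let $M'$ be a multiple of $M\prod_{\ell\in\Sigma}\ell^2$ with the same prime factors. For $e\mid M'/M$ let $\beta_e:X(M',s)\to X(M,s)$ be the map that divides $E$ by $C[e]$. Define a map on $T_pJ(M',s)\otimes\oo$ by
$$\varphi^\Sigma=\varphi\circ\prod_{\ell\in\Sigma}\left(\beta_1-\frac{a_\ell}{\ell\theta^2(\ell)}\beta_\ell+\frac{1_M(\ell)}{\ell\theta^2(\ell)}\beta_{\ell^2}\right),$$
where the product is expanded by the rule $\beta_e\beta_{e'}=\beta_{ee'}$.

\begin{lemma}\label{lem:deplete}
We have $\varphi^\Sigma\circ U_\ell=0$ for $\ell\in\Sigma$. The construction of $z$, carried out at level $M'$ with $\varphi^\Sigma$ in place of $\varphi$, yields $\EE_\Sigma z$.
\end{lemma}

\begin{proof}
We have $\beta_{\ell^i}U_\ell=\ell\langle\ell\rangle\beta_{\ell^{i-1}}$ for $i=1,2$. Moreover $\beta_1U_\ell$ equals $T_\ell\beta_1-\beta_\ell$ if $\ell\nmid M$, and $U_\ell\beta_1$ otherwise. This gives the first claim. By the main theorem of complex multiplication, $\beta_{\ell^i}$ sends the point of level $M'$ to $\Fr_\fl^ix_{p^m}$. The class of the latter is $\theta(\ell)^i\Fr_\fl^iy_{p^m}$, which gives the second claim.
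\end{proof}

\subsection{Adelic description}\label{sec:adelic}
Let $\Pi$ be the automorphic representation of $\mathrm{PGL}_2$ attached to $g\otimes\theta^{-1}$. Let $\mathcal A$ be the corresponding abelian variety; its field $\mathsf M$ of endomorphisms over $\QQ$ is totally real. As in \cite{YZZ}, we realize the finite part of $\Pi$ on $\varinjlim_U\Hom^0(J_U,\mathcal A)\otimes_{\mathsf M}\overline\QQ$, where $J_U$ runs over the Jacobians of the tower of modular curves. A point of this tower is an elliptic curve up to isogeny with a basis $(e_1,e_2)$ of its adelic Tate module. Its image in $X(M,s)$ has $C=\langle e_1/M\rangle$ and $P=e_1/p^s$.

A non-zero vector of $\Pi$ maps $T_pJ_U\otimes\oo$ onto a lattice in $V$. This lattice is independent of $U$, because $G_\QQ$ acts on the cokernel of $T_pJ_{U'}\to T_pJ_U$ through an abelian quotient. Multiply $\varphi$ by the function on connected components defined by $\theta$. After scaling, we may then view it as a vector $\varphi=\otimes\varphi_\ell$ of $\Pi$ whose lattice is $T$.

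The vector $\varphi_\ell$ is new for $\ell\neq p$. Write $n(b)=\mat1b01$ and $\bar n(b)=\mat10b1$. The vector $\varphi_p$ is fixed by $n(\ZZ_p)$ and $\bar n(p^s\ZZ_p)$, and
\begin{equation}\label{eq:ordvec}
\mat u001\varphi_p=\theta(u)\varphi_p\quad(u\in\ZZ_p^\times),\qquad\sum_{i\bmod p}\mat pi01\varphi_p=a_p\varphi_p.
\end{equation}

Put $\Delta=D_K/4$. Up to a root of unity, $y_{p^m}$ is the Kummer class of $\varphi(P_m)$, where $P_m$ is $\mathbb C/\oo_{p^m}$ with the following basis: $(p^m\sqrt\Delta,1)$ at $p$, the two idempotents at each $\ell\mid M$, and a basis of $\oo_K\otimes\ZZ_\ell$ at the other primes. At $p$, the element $x+\sqrt\Delta$ has matrix $\mathsf t_x=\mat x{p^{-m}}{p^m\Delta}x$. In $\mathrm{PGL}_2(\QQ_p)$, with $b=p^{-m}/x$, we have
\begin{equation}\label{eq:bruhat}
\mathsf t_x=\bar n(p^mx)\begin{pmatrix}0&1\\-p^{2m}(x^2-\Delta)&0\end{pmatrix}\bar n(p^mx)=n(b)\begin{pmatrix}1-p^{2m}\Delta b^2&0\\p^{2m}\Delta b&1\end{pmatrix}.
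\end{equation}
In particular,
\begin{equation}\label{eq:unip}
\mathsf t_x\varphi_p=n(b)\varphi_p\qquad\text{if }m\geq2s\text{ and }v_p(b)\geq-s.
\end{equation}

\section{Non-vanishing modulo $p$}\label{sec:mu}

The following argument is that of Cornut and Vatsal \cite{Cor,Vat}, which Howard adapted to families in \cite[\S3.1]{How07}. We give it because we need it for all data, including those with $p\mid D_K$ or with a prime $\ell\equiv1\pmod p$ dividing $M$.

\begin{prop}\label{prop:mu}
For every datum, the image $\bar z$ of $z$ in $H^1(K,\mathbf T/\varpi\mathbf T)$ is non-zero.
\end{prop}

\begin{proof}
Write $X=X(M,s)$, $J=J(M,s)$ and $\Tb_g=T_g/\varpi T_g$. Choose $\ell\nmid MpD_K$ whose Frobenius acts as $\tau$ on $K(\Tb_g,\mu_{Mp^s})$. The supersingular points of $X$ modulo $\ell$ are rational over $\mathbb F_{\ell^2}$. The Kummer map and $\varphi$ give a surjection
$$J(\mathbb F_{\ell^2})\otimes\oo\longrightarrow H^1(\mathbb F_{\ell^2},\Tb_g)=\Tb_g,$$
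and hence a function $\psi:X^{\mathrm{ss}}\to\Tb_g$.

The function $\psi$ is not constant. Otherwise the surjection defines an \'etale covering of $X_{\mathbb F_{\ell^2}}$ in which all supersingular points split completely. By Ihara's theorem \cite{Iha}, such a covering becomes trivial on the curve of full level $Mp^s$. Then $\Tb_g$ is a quotient of the cokernel of the corresponding map of Tate modules. The Galois action on that cokernel is abelian, which is a contradiction.

Let $G_0$ be the torsion subgroup of $\Gal(H_{p^\infty}/K)$, and lift its elements to $G_K^{\mathrm{ab}}$. Suppose that $\bar z=0$. For large $m$ the class $\sum_{t\in G_0}\chi(t)\,ty_{p^m}$ then vanishes modulo $\varpi$. Localizing its conjugates at a place above $\ell$, we find constants $c_t\in\mathbb F^\times$ with
\begin{equation}\label{eq:sum}
\sum_{t\in G_0}c_t\,\psi(\mathrm{red}(t\sigma x_{p^m}))=0\qquad\text{for all }\sigma\in G_K^{\mathrm{ab}}.
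\end{equation}

Let $D_0$ be the product of the primes $q\neq p$ dividing $D_K$. The group of fractional ideals prime to $p$, modulo those coming from $\QQ$, injects into $\Gal(H_{p^\infty}/K)$. Its intersection with $G_0$ is the group $G_1=\{\sigma_e:e\mid D_0\}$ generated by the primes above $D_0$. Adding to $x_{p^m}$ the kernel of the ideal of norm $D_0$ gives a point $x'_m$ of $X'=X(MD_0,s)$. For suitable lifts of the $\sigma_e$ we have $\beta_ex'_m=\sigma_ex_{p^m}$.

Representatives of $G_0/G_1$ are distinct modulo the $p$-rational elements of \cite{CV}, and $X'$ is geometrically connected. Therefore \cite[Corollary 2.10 and Theorem 3.5]{CV} show that, for large $m$, the map
$$G_K^{\mathrm{ab}}\longrightarrow(X'^{\,\mathrm{ss}})^{G_0/G_1},\qquad\sigma\mapsto(\mathrm{red}(t\sigma x'_m))_t$$
is surjective. By \eqref{eq:sum}, the function $\sum_{e\mid D_0}c_{\sigma_e}\psi\circ\beta_e$ is constant on $X'^{\,\mathrm{ss}}$.

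View functions on supersingular points as functions on the ideles of the definite quaternion algebra ramified at $\ell$. Suppose that $\psi_1,\psi_2$ have level prime to $q$ and that $\psi_1\beta_1+\psi_2\beta_q$ is constant. Then each $\psi_i$ is invariant under two adjacent conjugates of $\mathrm{GL}_2(\ZZ_q)$, hence under $\mathrm{SL}_2(\QQ_q)$. It is constant by strong approximation. Removing the primes of $D_0$ one at a time, we conclude that $\psi$ is constant. This contradiction proves the proposition.
\end{proof}

The $\mathbb F[[\Gamma]]$-module $H^1(K,\mathbf T/\varpi\mathbf T)$ is torsion-free, so $\EE_\Sigma\bar z\neq0$ as well. By Lemma \ref{lem:deplete} we obtain a form of Ihara's lemma.

\begin{cor}\label{cor:surj}
The map $\varphi^\Sigma$ is surjective onto $T_g$.
\end{cor}

\section{Controlling the local terms}

\subsection{A self-dual Selmer complex}\label{sec:complex}
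Fix a datum, and a set $\Sigma$ as above which contains the primes dividing $M$. Write $\EE=\EE_\Sigma$. Let $A$ be a complete Noetherian local $\LL$-algebra with finite residue field, and put $T_A=\mathbf T\otimes_\LL A$. Define $C(A)$ as the mapping fibre of
$$R\Gamma(G_{K,\Sigma\cup\{p\}},T_A)\longrightarrow\bigoplus_{\ell\in\Sigma}R\Gamma(K_\fl,T_A)\oplus\bigoplus_{v\mid p}R\Gamma(K_v,\Fi^-T_A).$$
The local condition is thus strict at $\fl$, relaxed at $\bar\fl$ and ordinary above $p$.

This complex is perfect and commutes with base change. Conjugation by $\tau$ identifies $\Hom(T_A,A(1))$ with $T_A$ and exchanges $\fl$ with $\bar\fl$. Duality \cite[\S\S6.3 and 6.7]{Nek} therefore gives
$$C(A)\cong R\Hom(C(A),A)[-3].$$
Over the residue field, $H^0$ and $H^3$ vanish. Hence $C(A)$ has a minimal model
$$C(A)=[A^r\xrightarrow{\ \partial\ }A^r]$$
in degrees $1$ and $2$. The duality is given by invertible matrices, one of which carries $\ker\partial$ onto $\ker\partial^t$. The ideal $\Fitt_1H^2(C(A))$ is generated by the entries of the adjugate matrix $\adj\partial$. For $w\in H^1(C(A))$ let $I(w)$ be the ideal generated by its coordinates.

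For $A=\LL$ or $\mathbb F[[\Gamma]]$ the local $H^0$ groups vanish, so $H^1(C(A))$ is a submodule of $H^1(K,T_A)$. By (E3), and because $\EE$ kills $H^1(K_\fl,\mathbf T)$, we have $\EE z\in H^1(C(\LL))$.

The same construction applies to $\TT\otimes_\RR R_\infty$, with $\Sigma$ the set of primes dividing $N$. If $\ell^2\mid N$ then $\TT^{I_\ell}=0$, and we put $t_\ell=0$. If $\ell\,\|\,N$ then $\TT^{I_\ell}$ has rank one, and Frobenius acts on it by $\ell t_\ell$ with $t_\ell=\pm1$ \cite[\S12.7.14]{Nek}. We obtain $\EE\zz\in H^1(C(R_\infty))$, where
$$\EE=\prod_{\ell\mid N}(1-t_\ell\ell^{-1}\gamma_\fl).$$

\subsection{Changing local conditions}
Let $S$ be a discrete valuation ring with fraction field $Q$. Let $C$ be a perfect complex over $S$ such that $C\otimes Q$ has one-dimensional $H^1$ and $H^2$ and no other cohomology. Fix a non-zero $z\in H^1(C\otimes Q)$ and a non-zero linear form $z^*$ on $H^2(C\otimes Q)$. Set
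$$d(C)=\ind(z)+\ind(z^*)-\sum_i(-1)^i\len H^i(C)_\tors,$$
where the indices refer to the lattices $H^1(C)/\tors$ and $\Hom(H^2(C),S)$. If a map $C_0\to C$ has a cone $Z$ with torsion cohomology, the long exact sequence gives
\begin{equation}\label{eq:cone}
d(C)=d(C_0)-\sum_i(-1)^i\len H^i(Z).
\end{equation}
In our applications $z^*$ is the global duality pairing against $\tau z$.

\subsection{Specializations}\label{sec:spec}
A \emph{specialization} $\alpha:\LL\to S$ is either the reduction map to $S=\mathbb F[[\Gamma]]$, or a character of $\Gamma$ with values in the ring of integers $S$ of a finite extension of $\oo[1/p]$. Write $T_\alpha$ and $z_\alpha$ for the specializations of $\mathbf T$ and $z$, and put $V_\alpha=T_\alpha\otimes Q$ and $W_\alpha=V_\alpha/T_\alpha$.

Call $\alpha$ \emph{regular} if $H^0(K_v,V_\alpha)=0$ for $v$ above $\Sigma$ and $H^0(K_v,\Fi^\pm V_\alpha)=0$ for $v\mid p$. The corresponding $H^2$ groups then vanish by duality and conjugation. All but finitely many characters are regular. So are the trivial character and the reduction map.

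For regular $\alpha$, define a Selmer structure $\FF$ on $V_\alpha$ by taking the unramified condition away from $p$ and $H^1(K_v,\Fi^+V_\alpha)$ at $v\mid p$. Propagate it to $T_\alpha$, $W_\alpha$ and $W_\alpha[\varpi^k]$ as in \cite{MR}. It is self-dual after conjugation by $\tau$. Let $\Sha_\alpha$ be the quotient of $H^1_\FF(K,W_\alpha)$ by its maximal divisible submodule. Put
\begin{align*}
c_v&=\len H^1(I_v,T_\alpha)^{\Fr_v=1}=\len H^1_{\mathrm{ur}}(K_v,W_\alpha)&&(v\mid M),\\
h_v&=\len H^0(K_v,\Fi^-W_\alpha)=\len H^2(K_{\bar v},\Fi^+T_\alpha)&&(v\mid p),\\
e_v&=\len\frac{H^1_\FF(K_v,T_\alpha)}{H^1(K_v,\Fi^+T_\alpha)}+\len H^2(K_v,\Fi^+T_\alpha)&&(v\mid p),
\end{align*}
and $b_\alpha=\sum_{v\mid M}c_v+2\sum_{v\mid p}h_v$. The number $c_v$ is the valuation of the Tamagawa factor. We have $e_v\leq h_v+h_{\bar v}$, since the quotient in the definition of $e_v$ embeds in $H^1(K_v,\Fi^-T_\alpha)_\tors$.

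For a character $\alpha$ we have $H^1(I_v,T_\alpha)_\tors=H^1(I_v,T)_\tors\otimes S$. Together with Lemma \ref{lem:basic}(ii), this shows that
\begin{equation}\label{eq:bounded}
b_\alpha/\ord_S(p)\ \text{ is bounded as $\alpha$ runs over the regular characters.}
\end{equation}

\begin{prop}\label{prop:control}
Let $\alpha$ be regular. Then $H^1(C(S))\otimes Q=H^1_\FF(K,V_\alpha)$. If this space has dimension one, $z_\alpha\neq0$ and $\alpha$ is a character, then
\begin{equation}\label{eq:control}
\ord_S I(\alpha(\EE)z_\alpha)^2-\ord_S\Fitt_1H^2(C(S))=2\ind(z_\alpha)-\len\Sha_\alpha-2\sum_{\ell\mid M}c_\fl-\sum_{v\mid p}e_v,
\end{equation}
where the index is taken in $H^1_\FF(K,T_\alpha)$.
\end{prop}

\begin{proof}
Let $C_\FF$ be the Selmer complex with local conditions $H^1_\FF(K_v,T_\alpha)[-1]$. Its $H^1$ is $H^1_\FF(K,T_\alpha)$. By Poitou--Tate duality, its $H^2$ is dual to $H^1_\FF(K,W_\alpha)$ and it has no other cohomology. Let $C_0$ be the complex with the strict condition above $\Sigma$ and the condition $H^1(K_v,\Fi^+T_\alpha)[-1]$ above $p$. It maps to $C_\FF$ and to $C(S)$, and both cones have torsion cohomology. This proves the first claim.

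For the class $z_\alpha$, duality gives $d(C_\FF)=2\ind(z_\alpha)-\len\Sha_\alpha$. It also shows that the left side of \eqref{eq:control} is $d(C(S))+2\ord_S\alpha(\EE)$. Two applications of \eqref{eq:cone} give
$$d(C_\FF)-d(C(S))=\sum_{\ell\in\Sigma}\left(\len H^1(K_\fl,T_\alpha)+\len H^2(K_{\bar\fl},T_\alpha)\right)+\sum_{v\mid p}e_v.$$
Both lengths at $\ell$ equal that of $H^0(K_\fl,W_\alpha)$. By inflation and restriction this is $\ord_S\alpha(\EE_\ell)+c_\fl$, where $c_\fl=0$ if $\ell\nmid M$.
\end{proof}

\section{Kolyvagin descent}\label{sec:descent}

\subsection{Derived classes}
Let $\alpha$ be regular. Put $S_k=S/\varpi^k$ and $W_k=W_\alpha[\varpi^k]\cong T_\alpha/\varpi^k$. Let $\mathcal P_k$ be the set of primes $\ell\nmid MpD_K$ whose Frobenius is conjugate to $\tau$ on $K(T_\chi/p^k)$. Let $\mathcal N_k$ be the set of their square-free products.

For $\ell\in\mathcal P_k$, choose a Frobenius element $\phi\in G_{\QQ_\ell}$ and a generator $\sigma$ of tame inertia. The group $G_{K_\ell}$ acts trivially on $W_k$, and evaluation at $\phi^2$ and $\sigma$ gives
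$$H^1(K_\ell,W_k)=W_k\oplus W_k=:H_f\oplus H_{\mathrm{tr}}.$$
Conjugation by $\phi$ sends $(a,b)$ to $(\phi a,-\phi b)$. Let $[\ ,\ ]$ be the alternating form on $T_\chi$. Up to a unit, the Tate pairing of one class with the conjugate of another is
\begin{equation}\label{eq:pairing}
\langle(a,b),(a',b')\rangle=[a,\phi b']+[a',\phi b].
\end{equation}
This form is perfect and symmetric.

For $n\in\mathcal N_k$, let $H^{(k)}(n)$ be the Selmer group of $W_k$ obtained from $\FF$ by imposing $H_{\mathrm{tr}}$ at the primes dividing $n$. For $j\leq k$ we have $H^{(j)}(n)=H^{(k)}(n)[\varpi^j]$. We say that an element has \emph{exponent} $i$ if its annihilator is $\varpi^iS$.

\begin{lemma}\label{lem:derived}
There are classes $\kappa_n^{(k)}\in H^{(k)}(n)$, for $n\in\mathcal N_k$, with the following properties.
\begin{itemize}
\item[(i)] $\kappa_n^{(j)}=\varpi^{k-j}\kappa_n^{(k)}$, and $\kappa_1^{(k)}$ is the reduction of $\varpi^{b_\alpha}z_\alpha$.
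\item[(ii)] For $n\ell\in\mathcal N_k$, the classes $\loc_\ell\kappa_{n\ell}^{(k)}$ and $\loc_\ell\kappa_n^{(k)}$ have the same exponent.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D_\ell=\sum_{i=1}^\ell i\sigma^i$ and $D_n=\prod_{\ell\mid n}D_\ell$. By (E1), the class $a_p^{-m}D_ny_{np^m}$ modulo $p^k$ descends uniquely to $H_{p^m}$. Pass to the limit over $m$, apply \eqref{eq:push} and $\alpha$, and multiply by $\varpi^{b_\alpha}$. This defines $\kappa_n^{(k)}$, and (i) is clear.

Before the last multiplication the class is unramified away from $np$, by (E3). At $v\mid M$, multiplication by $\varpi^{c_v}$ kills its image in $H^1(K_v,W_\alpha)$. At $v\mid p$, its image in $H^1(K_v,\Fi^-W_k)$ is unramified, hence killed by $\varpi^{h_v}$. After a further multiplication by $\varpi^{h_{\bar v}}$ it comes from $H^1(K_v,\Fi^+T_\alpha)$. At $\ell\mid n$, the operator $D_\ell$ acts on local unramified classes as $\ell(\ell+1)/2$, so the class lies in $H_{\mathrm{tr}}$. Thus $\kappa_n^{(k)}\in H^{(k)}(n)$.

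Part (ii) is Kolyvagin's computation. Let $y$ and $y'$ be $T$-valued cocycles representing $D_ny_{n\ell p^m}$ and $D_ny_{np^m}$. By (E1), there is an $a\in T$ such that $(\sigma-1)D_\ell y$ is the sum of $(\ell+1)y-t_\ell y'$ and the coboundary of $a$. The descent of $D_\ell y$ takes the value $a$ at $\sigma$. Evaluating at $\phi^2$ gives
$$(\phi^2-1)a=t_\ell\,y'(\phi^2)-(\ell+1)\,y(\phi^2).$$
By (E2), $y(\phi^2)\in\phi\,y'(\phi^2)+(\phi^2-1)T$. On $T$ we have $t_\ell-(\ell+1)\phi=-\ell\phi^{-1}(\phi^2-1)$, and $\phi^2-1$ is injective. Hence $a\equiv\phi\,y'(\phi^2)\pmod{p^k}$. The same holds for all Galois conjugates of $y$ and $y'$, and (ii) follows.
\end{proof}

\subsection{The upper bound}
The next proof is a variant of \cite[\S\S1.5--1.6]{How04}. We do not assume that the residual Selmer structure is stable under $\tau$.

\begin{prop}\label{prop:koly}
Suppose that $z_\alpha\neq0$. Then $H^1_\FF(K,V_\alpha)$ has dimension one, and
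$$\len\Sha_\alpha\leq2\ind(z_\alpha)+2b_\alpha.$$
If equality holds, then for every large $k$ there is an $n\in\mathcal N_k$ with $\kappa_n^{(1)}\neq0$.
\end{prop}

\begin{proof}
Fix a large $k$. Write $H(n)=H^{(k)}(n)$, $\bar H(n)=H^{(1)}(n)$ and $\kappa_n=\kappa_n^{(k)}$. Consider $n\in\mathcal N_{2k}$ with $\kappa_n\neq0$, and let $k-i(n)$ be the exponent of $\kappa_n$. Then $x_n=\varpi^{k-i(n)}\kappa_n^{(2k)}$ is an element of $H(n)$ of exponent $k$, and $\kappa_n=\varpi^{i(n)}x_n$. Put $x=\varpi^{k-1}x_n\in\bar H(n)$. We shall prove that
\begin{equation}\label{eq:claim}
\len H(n)-2i(n)\leq k.
\end{equation}
The case $n=1$ gives the first two assertions. If $\dim\bar H(n)=1$ then $H(n)=S_kx_n$, and \eqref{eq:claim} holds. Assume from now on that $\dim\bar H(n)\geq2$.

\emph{Adding a prime.} Let $\ell\in\mathcal P_{2k}$ be prime to $n$, with $\loc_\ell x\neq0$. Then $Y=\loc_\ell H(n)\subset H_f$ is isomorphic to $S_k\oplus S_e$ for some $e\geq0$. Its annihilator $Y^\perp\subset H_{\mathrm{tr}}$ is cyclic of length $k-e$.

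By global duality, the image $L$ of the Selmer group relaxed at $\ell$ is its own orthogonal complement. Since $L\cap H_f=Y$, the projection of $L$ to $H_{\mathrm{tr}}$ is $Y^\perp$. Choose $a+b\in L$ with $a\in H_f$ and with $b$ a generator of $Y^\perp$. By symmetry $2\langle a,b\rangle=\langle a+b,a+b\rangle=0$. Hence $a\in Y$ and $b\in L$. This proves that $\loc_\ell H(n\ell)=Y^\perp$.

It follows that $\len H(n\ell)=\len H(n)-2e$. By Lemma \ref{lem:derived}(ii), $\loc_\ell\kappa_{n\ell}$ has exponent $k-i(n)>0$. It lies in $\varpi^{i(n\ell)}Y^\perp$, so $i(n\ell)\leq i(n)-e$. Therefore
\begin{equation}\label{eq:step}
\len H(n)-2i(n)\leq\len H(n\ell)-2i(n\ell).
\end{equation}
It suffices to show that one or two such steps decrease $\len H(n)$.

\emph{Choosing the prime.} Let $\Omega=K(T_\chi/p^{2k})$. Restriction to $G_\Omega$ is injective on $H^1(K,W_1)$, by Lemma \ref{lem:basic}(i). Write $c=c^++c^-$ for the decomposition of a class under $\tau$. If $\phi$ is close to $\tau h$ with $h\in G_\Omega$, then
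$$\loc_\ell c=(1+\tau)c^+(h)+(1-\tau)c^-(h).$$
By absolute irreducibility, the values on $G_\Omega$ of $j$ independent classes span $W_1^j$. Consider the determinant of $(\loc_\ell x,\loc_\ell c)$ as a function of $h$. It is a quadratic form in those values. By polarization, it vanishes identically only if
$$x^+\otimes c^-=c^+\otimes x^-.$$
If this holds for all $c\in\bar H(n)$, then $\bar H(n)$ is a line or lies in one eigenspace of $\tau$. So if $\bar H(n)$ does not lie in an eigenspace, Chebotarev's theorem gives a prime $\ell$ with $\loc_\ell x\neq0$ and $e\geq1$.

Suppose that $\bar H(n)$ lies in an eigenspace. Choose any $\ell$ with $\loc_\ell x\neq0$. We may assume that $e=0$. Then $Y^\perp$ is free, so some $y\in\bar H(n\ell)$ has $\loc_\ell y\neq0$. By reciprocity, $\loc_\ell y$ is orthogonal to $\loc_\ell x$ for the pairing on $H^1(K_\ell,W_1)$. Formula \eqref{eq:pairing} shows that $y$ is not in the eigenspace of $x$. On the other hand, $\bar H(n\ell)$ contains the non-zero kernel of $\loc_\ell$ on $\bar H(n)$. The previous case therefore applies to $n\ell$.

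After finitely many steps we reach an $n$ with $\dim\bar H(n)=1$. This proves \eqref{eq:claim}. If equality holds in \eqref{eq:claim} at the start, then \eqref{eq:step} forces $i(n)=0$ at the end. This means that $\kappa_n^{(1)}\neq0$.
\end{proof}

\begin{thm}\label{thm:delta}
For every datum, $\partial$ has corank one over $\LL$ and over $\mathbb F[[\Gamma]]$. There is an element $\delta=\delta(g,K,\chi)$ of $\LL$, not divisible by $\varpi$, such that
\begin{equation}\label{eq:delta}
I(\EE z)^2=\delta\cdot\Fitt_1H^2(C(\LL)).
\end{equation}
For a regular character $\alpha$ with $z_\alpha\neq0$, the valuation $\ord_S\alpha(\delta)$ equals the right side of \eqref{eq:control}. In particular, whether $\delta$ is a unit does not depend on $\Sigma$.
\end{thm}

\begin{proof}
Propositions \ref{prop:mu}, \ref{prop:control} and \ref{prop:koly} show that $\partial$ has corank one over $\mathbb F[[\Gamma]]$. Since $w=\EE z$ is non-zero, the same holds over $\LL$. Let $w'\in\ker\partial^t$ be the image of $w$ under duality. The columns of $\adj\partial$ lie in $\ker\partial$ and its rows lie in $\ker\partial^t$. Hence
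\begin{equation}\label{eq:matrix}
w\cdot w'^{\,t}=\delta\,\adj\partial
\end{equation}
for some $\delta$ in the fraction field of $\LL$. This gives \eqref{eq:delta}. Both matrices are non-zero modulo $\varpi$, so $\delta$ is a unit at the prime $\varpi\LL$.

Let $\alpha$ be a regular character with $z_\alpha\neq0$. By Proposition \ref{prop:koly}, both matrices are non-zero at $\alpha$, and Proposition \ref{prop:control} computes $\ord_S\alpha(\delta)$. The result is at least $-4b_\alpha$. By \eqref{eq:bounded}, $v_p(\alpha(\delta))$ is bounded below outside a finite set of characters. So $\delta$ has no pole in the open unit disc, and it lies in $\LL$.
\end{proof}

\section{Congruences}\label{sec:cong}

Two wild forms are \emph{congruent} if they have the same $\theta$ and their eigenvalues $a_\ell$ agree modulo $\varpi$, for $\ell=p$ and for almost all $\ell$. Their residual representations are then isomorphic, compatibly with $\Fi^+$.

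\subsection{Invariance of the conjecture}

\begin{prop}\label{prop:cong}
Let $(g,K,\chi)$ and $(g',K,\chi)$ be data, with $g$ and $g'$ congruent. Then $\delta(g,K,\chi)$ is a unit if and only if $\delta(g',K,\chi)$ is a unit.
\end{prop}

\begin{proof}
Use the same $\Sigma$ and $M'$ for both forms. By Lemma \ref{lem:deplete}, the reductions of the two maps $\varphi^\Sigma$ factor through the quotient of $T_pJ(M',s)\otimes\oo$ by one and the same maximal ideal of the full Hecke algebra. This ideal is ordinary, non-Eisenstein and $p$-distinguished. The quotient therefore has dimension two, by \cite[Th\'eor\`eme 7]{MT} or \cite[Proposition 3.3.1]{EPW}. By Corollary \ref{cor:surj}, the two reductions differ by an isomorphism of the residual representations.

This isomorphism identifies the two complexes $C(\mathbb F[[\Gamma]])$. By Lemma \ref{lem:deplete} it also identifies the two classes $\EE\bar z$. Reducing \eqref{eq:delta}, we see that the two elements $\delta$ generate the same ideal of $\mathbb F[[\Gamma]]$.
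\end{proof}

\subsection{Lowering Selmer ranks}

\begin{prop}\label{prop:raise}
Let $L$ be a finite compositum of quadratic fields. Let $g_0$ be a wild form whose tame level is a product of primes that split completely in $L$. There is a wild form $g$, congruent to $g_0$ and with the same property, such that
$$\dim H^1_f(\QQ,V\otimes\epsilon)\leq1\qquad\text{for every character $\epsilon$ of }\Gal(L/\QQ).$$
\end{prop}

\begin{proof}
Given $g$, let $G$ be the Galois group of the maximal extension of $\QQ$ unramified outside $Mp\infty$ and the primes ramified in $L$. Put $\rho_\epsilon=\dim H^1(G,V\otimes\epsilon)$ and $\rho(g)=\sum_\epsilon\rho_\epsilon$. These numbers do not change if more ramification is allowed. The Euler characteristic formula gives $\rho_\epsilon\geq1$. Among the forms congruent to $g_0$ with tame level as required, choose $g$ with $\rho=\rho(g)$ minimal.

The space $H^1_f(\QQ_p,V\otimes\epsilon)$ has dimension one. So it suffices to show that $\loc_p$ is injective on each $H^1(G,V\otimes\epsilon)$. Suppose that this fails for $\epsilon_0$. For each $\epsilon$, choose a cocycle $x_\epsilon$ representing a non-torsion class of $H^1(G,T\otimes\epsilon)$. After multiplying by a power of $p$, we may take $x_{\epsilon_0}$ to be locally trivial at every prime that ramifies in $G$.

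\emph{Step 1: auxiliary primes.} There is an element $\gamma\in G_{L(\mu_{p^s})}$ with eigenvalues $1$ and $u\neq1$ on $T$, such that
\begin{equation}\label{eq:gamma}
(\gamma-u)x_\epsilon(\gamma)\neq0\qquad\text{for all }\epsilon.
\end{equation}
Indeed, inertia at $p$ contains elements with such eigenvalues. The image of $G_\QQ$ on $T\otimes\epsilon$ contains a non-trivial scalar, by the proof of Lemma \ref{lem:basic}(i). Hence $x_\epsilon$ is non-zero on $G_{L(T)}$, and its values there span $V$. Multiplying $\gamma$ by a suitable element of $G_{L(T)}$ achieves \eqref{eq:gamma}.

For each large $n$, choose a prime $q$ unramified in $G$, with a Frobenius element $\phi$ that agrees with $\gamma$ on $L(\mu_{p^s})$, on $T/p^n$ and on the cocycles $x_\epsilon$ modulo $p^n$. Then $q$ splits completely in $L$, and
$$q\equiv1\pmod{p^s},\qquad q\equiv u\pmod{p^n},\qquad a_q\equiv q+1\pmod{p^n}.$$

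\emph{Step 2: raising the level.} Let $H$ and $H'$ be the Tate modules of $J(M,s)$ and $J(Mq,s)$ over $\oo$. Localize them at the maximal ideal defined by $g$ in the algebra generated by $U_p$, the diamond operators and the $T_\ell$ with $\ell\nmid Mpq$. By Ihara's lemma \cite{Rib}, the map $(\beta_{1*},\beta_{q*}):H'\to H^2$ is surjective, and $(\beta_1^*,\beta_q^*):H^2\to H'$ has torsion-free cokernel $H^{\mathrm{new}}$. The surjection $\varphi\circ(\beta_{1*}-\beta_{q*})$ restricts on $H^2$ to $(q+1-a_q)(\varphi,-\varphi)$. It therefore induces a surjection $H^{\mathrm{new}}\to T_g/p^n$.

Let $\mathbb H$ be the $\oo$-algebra generated by the $T_\ell$ on the part of $H^{\mathrm{new}}[1/p]$ with nebentype $\theta^2$. The projector to this part has denominator dividing $p^s$. So the eigenvalues of $g$ define a homomorphism
$$\mathbb H\longrightarrow A:=\oo/p^{n-s}.$$
The ring $\mathbb H$ is reduced and local. Its points in characteristic zero are wild forms $g'$ congruent to $g$, whose tame level divides $Mq$ and is divisible by $q$. By \cite{Car}, their self-dual representations come from a free $\mathbb H$-module $\mathcal T$ of rank two, and $\mathcal T\otimes_{\mathbb H}A\cong T\otimes A$. For each $g'$ the eigenvalues of $\phi$ are $\pm(1,q)$. The sign is $+$, because the trace is $2$ modulo $\varpi$. Hence $(\phi-q)(\phi-1)=0$ on $\mathcal T$.

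\emph{Step 3: a Fitting ideal.} Let $G'$ be defined like $G$, but with ramification also allowed at $q$. For a finitely generated $\mathbb H$-module $Y$, put
$$\mathrm{Sel}(Y)=\bigoplus_\epsilon\left\{c\in H^1(G',\mathcal T\otimes\epsilon\otimes_{\mathbb H}Y):(\phi-q)c(\phi)=0\right\}.$$
The condition depends only on the class of $c$, by Step 2. The cohomology of $G'$ is computed by a complex of finite free $\mathbb H$-modules that starts in degree one, and the condition is functorial in $Y$. So $\mathrm{Sel}(Y)=\Hom(X,Y)$ for a finitely generated $\mathbb H$-module $X$.

At a point $g'$ the condition is empty, because the rational cohomology at $q$ vanishes. Thus $X$ has rank $\rho(g')\geq\rho$ at every such point. Since $\mathbb H$ is reduced, $\Fitt_{\rho-1}X=0$. The $A$-module $\mathrm{Sel}(A)$ is isomorphic to $X\otimes A$, so
\begin{equation}\label{eq:fittzero}
\Fitt_{\rho-1}\mathrm{Sel}(A)=0\quad\text{in }A.
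\end{equation}

\emph{Step 4: counting generators.} Say that an $A$-module depending on $n$ has \emph{size at most $a$} if it has a submodule generated by $a$ elements whose index is bounded independently of $n$. The module $H^1(G,T\otimes\epsilon\otimes A)$ has size at most $\rho_\epsilon$. Evaluation at a generator $\sigma$ of tame inertia at $q$ embeds its cokernel in $H^1(G',T\otimes\epsilon\otimes A)$ into the kernel of $\gamma-u$ on $T\otimes A$. Up to bounded index, this kernel is spanned by a $u$-eigenvector of $\gamma$ in $T$.

For $\epsilon=\epsilon_0$, reciprocity against $x_{\epsilon_0}$ gives $[c(\sigma),x_{\epsilon_0}(\gamma)]=0$. By \eqref{eq:gamma}, the $u$-eigenvector pairs non-trivially with $x_{\epsilon_0}(\gamma)$. So in this case the cokernel is bounded. Therefore $H^1(G',T\otimes\epsilon\otimes A)$ has size at most $\rho_\epsilon+1$ in general, and at most $\rho_{\epsilon_0}$ for $\epsilon_0$.

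By \eqref{eq:gamma} again, one coordinate of $c\mapsto(\phi-q)c(\phi)$ is a map to $A$ with bounded cokernel. Passing to its kernel lowers each of these bounds by one. Hence $\mathrm{Sel}(A)$ has size at most $\rho-1$. For large $n$ this contradicts \eqref{eq:fittzero}.
\end{proof}

\section{Auxiliary fields in which $p$ splits}\label{sec:split}

\subsection{The lower bound}
Suppose that $p=\fp\bar\fp$ and all primes dividing $N$ split in $K$. A superscript $\mathrm{ur}$ denotes completed extension of scalars to the maximal unramified extension of $\oo$.

Let $\Phi=\sum_{p\nmid n}b_nq^n$ be a $p$-adic modular function of weight zero and tame level $\Gamma_0(N)$, with coefficients in $A=\oo$ or $\RR$. Its Serre--Tate expansions at the CM points define an element $\mathcal L_\Phi\in A^{\mathrm{ur}}[[\Gamma]]$, compatibly with specialization; see \cite[\S3]{CH} and \cite[\S2]{Cas}. For $A=\oo$ and a character $\alpha$ of finite order and large conductor $p^m$,
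\begin{equation}\label{eq:ST}
v_p\left(\alpha^{\pm1}(\mathcal L_\Phi)\right)=v_p\Big(\sum_{\sigma\in\Gal(H_{p^m}/K)}\alpha(\sigma)^{-1}\Phi(\sigma x_{p^m})\Big)-\frac m2.
\end{equation}
The term $m/2$ is the valuation of a Gauss sum. The sign in $\alpha^{\pm1}$ depends on conventions and plays no role below.

Let $h\in S_{2r}(\Gamma_0(N))$ be a $p$-ordinary newform. Write $\mathcal L_h$ for the element attached to $\sum_{p\nmid n}a_n(h)n^{-r}q^n$. Its square is the $p$-adic $L$-function of Bertolini, Darmon and Prasanna \cite{BDP}. If the residual representation is absolutely irreducible over $K$, then $\mathcal L_h\not\equiv0\pmod\varpi$ by Hsieh \cite[Theorem B]{Hsi}.

Let $X(h)$ be the Pontryagin dual of the Selmer group of the self-dual twist of $h$ over the $\ZZ_p^2$-extension of $K$, with the strict condition at one prime above $p$ and the relaxed condition at the other.

\begin{thm}[Wan, Xu]\label{thm:WX}
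Fix $N$ and an absolutely irreducible residual representation $\bar\rho$. There are a real quadratic field $F$ and an imaginary quadratic field $K$ with the following properties.
\begin{itemize}
\item[(i)] The discriminant $D_F$ is prime to $Np$, and $\bar\rho|_{G_K}$ is absolutely irreducible. The primes dividing $2NpD_F$, and those in any prescribed finite set, split in $K$.
\item[(ii)] Let $h$ be as above with residual representation $\bar\rho$, and let $h^F$ be its twist by the character of $F$. Then $(\mathcal L_h\mathcal L_{h^F})^2$ divides the image of $\ch X(h)\cdot\ch X(h^F)$ in $\LL^{\mathrm{ur}}[1/p]$.
\end{itemize}
\end{thm}

This is the restriction to the anticyclotomic line of the product divisibility in \cite[\S5]{Xu}. That result extends \cite[Proposition 5.2.1]{BCS} to all even weights and rests on \cite{Wan}. The conditions on $F$ and $K$ there concern the splitting of primes and residual irreducibility. The restriction of the two-variable $p$-adic $L$-function is identified with $\mathcal L_h^2$ in the second main theorem of \cite{Xu}. Exchanging the strict and relaxed primes amounts to applying the involution $\gamma\mapsto\gamma^{-1}$ of $\Gamma$, which does not affect $\lambda$-invariants.

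\subsection{The conjecture over the auxiliary fields}

\begin{prop}\label{prop:split}
Let $\TT$ come from any Hida family and critical character as in the introduction. Let $K$ be given by Theorem \ref{thm:WX}. Then $\delta(g,K,1)$ is a unit for every wild member $g$.
\end{prop}

\begin{proof}
Define $B(A)$ like $C(A)$, but with the strict condition at $\fp$ and the relaxed condition at $\bar\fp$. It is again represented by a square matrix in degrees $1$ and $2$. Let $\mathfrak b\in R_\infty$ be the determinant of this matrix for the family. Let $\mathcal L\in\RR^{\mathrm{ur}}[[\Gamma]]$ be attached to $\sum_{p\nmid n}\mathbf a_n\Theta(n)^{-1}n^{-1}q^n$, where the $\mathbf a_n$ are the coefficients of the family. Subscripts will denote specializations, and a superscript $F$ will refer to the family twisted by the character of $F$.

\emph{Step 1: transfer to weight two.} At infinitely many arithmetic primes, $\Theta$ specializes to the $(r-1)$-st power of the cyclotomic character, with $r>1$. These primes correspond to newforms $h\in S_{2r}(\Gamma_0(N))$.

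Form the complex $B$ for $h$ over the $\ZZ_p^2$-extension. By Poitou--Tate duality, the characteristic ideal of its $H^2$ is the product of $\ch X(h)$ and the characteristic ideals of three kinds of local groups. These are $H^1$ at $\fl$, $H^2$ at $\bar\fl$, and $H^2$ at $\bar\fp$. The last is pseudo-null. Each of the first two gives an Euler factor that restricts to $\EE_\ell$ on $\Gamma$. By base change, $\mathfrak b_h$ is $\EE^2$ times the image of $\ch X(h)$.

Thus Theorem \ref{thm:WX} says that $(\EE\mathcal L\cdot\EE^F\mathcal L^F)^2$ divides $\mathfrak b\,\mathfrak b^F$ after specializing at any such $h$ and inverting $p$. By Hsieh's theorem, the first element is a unit times a distinguished polynomial. The remainder in the Weierstrass division of $\mathfrak b\,\mathfrak b^F$ by this polynomial vanishes at infinitely many arithmetic primes, so it is zero. Specializing at $g$, we get
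\begin{equation}\label{eq:lower}
(\EE\mathcal L_g\cdot\EE^F\mathcal L^F_g)^2\ \big|\ \mathfrak b_g\mathfrak b_g^F.
\end{equation}

\emph{Step 2: the reciprocity law.} By Lemma \ref{lem:basic}(ii), the complexes $R\Gamma(K_v,\Fi^\pm\mathbf T)[1/p]$ for $v\mid p$ are free of rank one over $\LL[1/p]$, placed in degree one. Let $\xi\in\LL[1/p]$ be the coordinate of $\loc_\fp z$ in a basis. We claim that
\begin{equation}\label{eq:xi}
\xi\neq0,\qquad\lambda(\xi)\leq\lambda(\mathcal L_g).
\end{equation}
This is a weak form of Castella's explicit reciprocity law \cite{Cas}. We recall the argument to make clear that it applies on every branch.

By a \emph{constant} we mean a quantity independent of the finite order character $\alpha$, whose conductor $p^m$ is large. The Coleman map for the character $\Fi^+\mathbf T$ (see \cite[\S5]{CH} or \cite[\S3]{Cas}) is a $\LL$-linear map $\mathrm{Col}:H^1(K_\fp,\Fi^+\mathbf T)\to\LL^{\mathrm{ur}}[1/p]$. It interpolates the Bloch--Kato logarithm divided by a Gauss sum. So, up to an additive constant,
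$$v_p\left(\alpha(\mathrm{Col}\,\loc_\fp z)\right)=v_p\Big(\sum_\sigma\alpha(\sigma)^{-1}\log\sigma\varphi(P_m)\Big)-\frac m2.$$

The Kirillov model shows that $\varphi^{\mathrm{new}}=\sum_{a\in(\ZZ/p^s)^\times}\theta(a)n(a/p^s)\varphi$ is a newvector of $\Pi$. By \eqref{eq:unip}, replacing $\varphi$ with $\varphi^{\mathrm{new}}$ multiplies the last sum by a Gauss sum of $\theta$, whose valuation is constant. The function $\Phi=\sum_{p\nmid n}a_n\theta(n)^{-1}n^{-1}q^n$ is a rigid analytic primitive of the differential of $g\otimes\theta^{-1}$ on the ordinary component of $X_0(Np^{2s})$ containing $\infty$. The conjugates of $P_m$ lie on this component. On it, $\Phi$ agrees with $\log\circ\,\varphi^{\mathrm{new}}$ up to a constant factor \cite[Appendix A]{LZZ}.

Comparing with \eqref{eq:ST}, we see that $\mathrm{Col}\,\loc_\fp z$ is non-zero and has the same $\lambda$-invariant as $\mathcal L_g$. It is divisible by $\xi$, which proves \eqref{eq:xi}.

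\emph{Step 3: duality.} Localize at a height one prime $\fP\neq\varpi\LL$, and put $S=\LL_\fP$. Let $C_0$ be strict at $\fp$ and otherwise the same as $C$. Let $a$ be the index of $\loc_\fp$ of a generator of $H^1(C)$. There are exact sequences
$$0\to S/\fP^a\to H^2(C_0)\to H^2(C)\to0,\qquad S\to H^2(C_0)\to H^2(B)\to0.$$
The composite $S\to H^2(C)/\tors$ is the transpose of $\loc_\fp$, so its cokernel has length $a$. Hence $\len H^2(B)=\len H^2(C)_\tors+2a$. In other words, $\delta(g,K,1)\,\mathfrak b_g=(\EE\xi)^2$ up to a unit of $\LL[1/p]$.

By \eqref{eq:xi}, $\mathfrak b_g\neq0$ and $\lambda(\delta)+\lambda(\mathfrak b_g)\leq2\lambda(\EE\mathcal L_g)$. The same holds for the twist of $g$ by $F$. Adding the two inequalities and using \eqref{eq:lower}, we find $\lambda(\delta)=0$. Since $\varpi\nmid\delta$, the element $\delta$ is a unit.
\end{proof}

\section{Changing the imaginary quadratic field}\label{sec:GZ}

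\subsection{The toric integral at $p$}
Fix a wild form $g$ and put $m=2s$. Let $(\ ,\ )$ be an invariant bilinear form on $\Pi_p$. Let $K$ be any imaginary quadratic field, and let $\epsilon$ be a character of $\QQ_p^\times$ with $\epsilon^2=1$. In the notation of \S\ref{sec:adelic}, put
$$\mathcal I(K,\epsilon)=\int_{\QQ_p}(\mathsf t_x\varphi_p,\varphi_p)\,\epsilon(x^2-\Delta)\,\frac{dx}{|x^2-\Delta|_p}.$$

\begin{lemma}\label{lem:toric}
There is a number $c$, depending only on $\varphi_p$ and the form, such that $\sqrt{|D_K|}\,\mathcal I(K,\epsilon)$ is $c$ times an algebraic $p$-adic unit.
\end{lemma}

\begin{proof}
By \eqref{eq:unip}, the region $v_p(x)<s-m$ contributes a multiple of
$$\Big(\int_{p^{1-s}\ZZ_p}n(b)\varphi_p\,db,\ \varphi_p\Big).$$
The matrices $\mat u001$ with $u\in\ZZ_p^\times$ act on both arguments by $\theta(u)$. Since $\theta^2\neq1$, this contribution is zero.

Put $\Psi(y)=\left(\mat01{-y}0\varphi_p,\varphi_p\right)$. For $v_p(y)\geq s$, the relations \eqref{eq:ordvec} and invariance under $\bar n(p^s\ZZ_p)$ give $\Psi(uy)=\theta(u)\Psi(y)$ and $p\Psi(py)=a_p\Psi(y)$. In this range $\Psi$ is therefore a multiple of the character $\nu$ with $\nu|_{\ZZ_p^\times}=\theta$ and $\nu(p)=a_p/p$. By the first factorization in \eqref{eq:bruhat}, $\mathcal I(K,\epsilon)$ is a fixed multiple of
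$$\int_{p^{s-m}\ZZ_p}\nu\epsilon(x^2-\Delta)\,\frac{dx}{|x^2-\Delta|_p}.$$
This converges absolutely, because $|a_p|=\sqrt p$.

On a shell $v_p(x)=i\leq0$, the substitution $y=x^2-\Delta$ is two-to-one, with Jacobian of constant absolute value. Its image is stable under $1+p\ZZ_p$, on which $\nu\epsilon$ is non-trivial. So the shell contributes zero.

There remains $p\ZZ_p$. Put $e=v_p(\Delta)\in\{0,1\}$. The contribution is
$$\frac{\nu\epsilon(-\Delta)}{|\Delta|_p}\int_{p\ZZ_p}\theta(1-x^2/\Delta)\,dx.$$
The factor in front is $a_p^e$ times a root of unity. On $1+p\ZZ_p$, the character $\theta$ is the logarithm followed by an additive character of conductor $p^s$. The isometric change of variable $x'^2=-\Delta\log(1-x^2/\Delta)$ turns the integral into a quadratic Gauss integral. Its value is $p^{-(s+e)/2}$ times a fourth root of unity. Finally, $\sqrt{|D_K|}\,p^{-e/2}$ is a $p$-adic unit.
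\end{proof}

\subsection{The Gross--Zagier formula}
Let $K$ be split at the primes dividing $M$. Let $\chi$ be the restriction to $G_K$ of a Dirichlet character $\epsilon$ with $\epsilon^2=1$; here $\chi$ may be ramified. The function $L(s,\Pi_K\otimes\chi)$ has sign $-1$, since $\Pi_p$ is a principal series.

For a pure tensor $\varphi'\in\Pi$, let $P_\chi(\varphi')$ be the average of $\chi(\sigma)\,\sigma\varphi'(P_m)$ over $G_K$. A polarization gives a bilinear N\'eron--Tate pairing on $\mathcal A(\overline\QQ)\otimes_{\mathsf M}\overline\QQ$. Let $\eta$ be the character of $K$. The formula of Yuan, Zhang and Zhang \cite[Theorem 1.2]{YZZ} reads
$$\langle P_\chi(\varphi'),P_\chi(\varphi')\rangle=c_\Pi\,\frac{L'(\frac12,\Pi_K\otimes\chi)}{L(1,\eta)^2\sqrt{|D_K|}}\prod_\ell Q_\ell,$$
where $c_\Pi$ does not depend on $K$, $\chi$ or $\varphi'$, and
$$Q_\ell=\frac{L_\ell(1,\eta)L_\ell(1,\Pi,\mathrm{ad})}{\zeta_\ell(2)L_\ell(\frac12,\Pi_K\otimes\chi)}\int_{K_\ell^\times/\QQ_\ell^\times}(t\varphi'_\ell,\varphi'_\ell)\chi(t)\,dt.$$
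The local units have volume one here, which accounts for the factor $\sqrt{|D_K|}$. We normalize $(\varphi_\ell,\varphi_\ell)=1$ for $\ell\nmid Mp$. For such $\ell$ we have $Q_\ell=1$ whenever $\varphi'_\ell=\varphi_\ell$ and $\chi$ is unramified at $\ell$. This includes the primes ramified in $K$, where the integral is $1+\chi(\varpi_{K_\ell})t_\ell/(\ell+1)$.

Suppose that $\varphi'_\ell=\varphi_\ell$ for all $\ell\mid Mp$, and that $\chi$ is trivial at the primes dividing $M$. Then the factors $Q_\ell$ with $\ell\mid M$ do not depend on $K$ or $\chi$. At $p$ we have $L_p(\frac12,\Pi_K\otimes\chi)=1$ and $dt=L_p(1,\eta)\,dx/|x^2-\Delta|_p$. So $Q_p$ is a fixed multiple of $L_p(1,\eta)^2\,\mathcal I(K,\epsilon)$. The class number formula gives
$$[H_{p^m}:K]=\frac{p^m\sqrt{|D_K|}\,L(1,\eta)}{\pi L_p(1,\eta)}.$$
Put $y=a_p^{-m}[H_{p^m}:K]\,P_\chi(\varphi')$. Lemma \ref{lem:toric} now shows that
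\begin{equation}\label{eq:GZ}
\langle y,y\rangle=c_g\cdot u\cdot L'(\tfrac12,\Pi_K\otimes\chi)\prod_{\ell\nmid Mp}Q_\ell,
\end{equation}
where $u$ is an algebraic $p$-adic unit and $c_g$ does not depend on $K$, $\chi$ or $\varphi'$.

\subsection{Four fields}
We return to the family and the field $K$ of the introduction.

\begin{thm}\label{thm:unit}
Assume Hypothesis \ref{hyp}. Then $\delta(g_0,K,1)$ is a unit for every wild member $g_0$ of the family.
\end{thm}

\begin{proof}
Put $D=D_K$. Write $\epsilon_D=\epsilon'\epsilon''$, where $\epsilon'$ has conductor $D_0$ prime to $p$ and $\epsilon''$ has conductor dividing $p$. For a wild form $g$ of tame level prime to $D$, let $g^K$ be the wild form with newform $g\otimes\epsilon'$ and character $\theta\epsilon''$. Its self-dual representation is $T\otimes\epsilon_D$. The family can be twisted in the same way.

\emph{Step 1: the four data.} Apply Proposition \ref{prop:split} to the family. We get a field $K'$ of discriminant $D'$, split at the primes dividing $2NpD$, such that $\delta(g_0,K',1)$ is a unit. Apply it to the twisted family. We get a field $K''$ of discriminant $D''$, split at the primes dividing $2NpDD'$, such that $\delta(g_0^K,K'',1)$ is a unit.

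The discriminants $D,D',D''$ are pairwise coprime. Let $K^*$ be the imaginary quadratic field of discriminant $DD'D''$. It is ramified at a prime where $\Tb$ is unramified, so $\Tb$ is absolutely irreducible over $K^*$.

Let $g$ be given by Proposition \ref{prop:raise} for $L=KK'K''$. Consider the following data. In each case $\mathrm{Ind}\,T_\chi$ is the sum of two twists $T\otimes\epsilon_d$.
$$\begin{array}{c|c|c}
i&\text{datum}&\text{the two values of }d\\\hline
1&(g,K,1)&1,\ D\\
2&(g,K^*,\epsilon_{D'})&D',\ DD''\\
3&(g,K',1)&1,\ D'\\
4&(g^K,K'',1)&D,\ DD''
\end{array}$$
Let $\delta_i$ be the corresponding elements. By Proposition \ref{prop:cong}, $\delta_3$ and $\delta_4$ are units, and it suffices to prove that $\delta_1$ is a unit.

Put $r(d)=\dim H^1_f(\QQ,V\otimes\epsilon_d)$, so that $r(d)\leq1$. Nekov\'a\v{r}'s parity theorem for self-dual twists of ordinary forms \cite[Theorem 12.2.3]{Nek} says that $(-1)^{r(d)}$ is the sign of $L(s,\Pi\otimes\epsilon_d)$. Hence each row contains one $d$ with $r(d)=1$ and sign $-1$, and one with $r(d)=0$ and sign $+1$. Let $L_i'$ be the central derivative of the product of the two $L$-functions in row $i$. Then
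\begin{equation}\label{eq:L}
L_1'L_2'=L_3'L_4'.
\end{equation}

\emph{Step 2: heights.} Let $z_i$ be the Heegner class of the $i$-th datum at the trivial character of $\Gamma$. For $i\leq3$ it is, up to a unit, the Kummer class of the point $y_i=y$ of \eqref{eq:GZ} with $\varphi'=\varphi$. All the factors $Q_\ell$ in \eqref{eq:GZ} are then $1$.

For $i=4$ take $\chi=\epsilon_D|_{G_{K''}}$. For $q\mid D_0$, normalize the Kirillov model of $\Pi_q$ so that $\varphi_q$ takes the value $1$ at $1$. Let $\varphi'_q$ be the function $\epsilon_{D,q}1_{\ZZ_q^\times}$, and put $\varphi'_\ell=\varphi_\ell$ at the other primes. Multiplying $\varphi'$ by $\epsilon_D\circ\det$ gives a vector of the kind attached to $g^K$ in \S\ref{sec:adelic}. We must check that its lattice is $T\otimes\epsilon_D$.

Let $\Sigma$ be the set of primes dividing $D_0$. The vector $\varphi^\Sigma$ has Kirillov function $1_{\ZZ_q^\times}$ at each $q\in\Sigma$. Its lattice is $T$, by Corollary \ref{cor:surj} for the datum $(g,K'',1)$. By Fourier inversion on $\ZZ/D_0$, each of $\varphi'$ and $\varphi^\Sigma$ is an $\oo$-linear combination of unipotent translates of the other. So $\varphi'$ has lattice $T$, as required. Thus $z_4$ is, up to a unit, the Kummer class of the point $y_4$ attached to $\varphi'$.

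At $q\mid D_0$ the torus is the diagonal one. For a Kirillov function $W$ and a character $\epsilon$ with $\epsilon^2=1$, the toric integral is a fixed multiple of
$$\epsilon(-1)\Big(\int W(t)\epsilon(t)\,d^\times t\Big)^2.$$
The inner integral equals $L(\frac12,\Pi_q\otimes\epsilon)$, both for $(\varphi_q,1)$ and for $(\varphi'_q,\epsilon_{D,q})$. Hence $Q_q=\pm1$. From \eqref{eq:GZ} and \eqref{eq:L} we obtain an algebraic $p$-adic unit $u$ with
\begin{equation}\label{eq:heights}
\langle y_1,y_1\rangle\langle y_2,y_2\rangle=u\,\langle y_3,y_3\rangle\langle y_4,y_4\rangle.
\end{equation}

\emph{Step 3: indices.} The trivial character is regular, and for it $\FF$ is the Bloch--Kato structure. So for each datum $\partial$ has corank one at the trivial character. Since $\delta_3$ and $\delta_4$ are units, \eqref{eq:matrix} shows that $z_3$ and $z_4$ are non-zero.

The $\epsilon_d$-part of $\mathcal A(L)\otimes_{\mathsf M}\overline\QQ$ has dimension at most $r(d)$, and the height pairing on it is non-degenerate. The point $y_i$ lies in this part for the one $d$ in its row with $r(d)=1$. Hence the right side of \eqref{eq:heights} is non-zero. Moreover $(y_1,y_2)$ equals $(ay_3,by_4)$ or $(ay_4,by_3)$, for some algebraic numbers $a,b$. By \eqref{eq:heights}, $(ab)^2=u$. All indices may be computed in $H^1(L,T)$, because $p\nmid[L:\QQ]$. Therefore
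$$\ind(z_1)+\ind(z_2)=\ind(z_3)+\ind(z_4).$$

Now use Theorem \ref{thm:delta} to compute the valuation of the constant term $\delta_i(1)$ by \eqref{eq:control}. By Shapiro's lemma, $\len\Sha+\sum_{v\mid p}e_v$ is a sum of two terms, one for each $d$ in the row and depending only on $d$. The Tamagawa term is the same in all four rows. Indeed, the primes dividing $M$ split completely in $L$, and $H^1(I_q,T\otimes\epsilon_D)=0$ for $q\mid D_0$. Rows $1,2$ and rows $3,4$ contain the same four values of $d$. Consequently
$$v_p(\delta_1(1))+v_p(\delta_2(1))=v_p(\delta_3(1))+v_p(\delta_4(1))=0.$$
Both $\delta_1$ and $\delta_2$ are integral by Theorem \ref{thm:delta}. So both are units.
\end{proof}

\section{Howard's main conjecture}

Throughout this section we assume Hypothesis \ref{hyp}.

\begin{thm}\label{thm:fitt}
We have $I(\EE\zz)^2=\Fitt_1H^2(C(R_\infty))$. This ideal is not contained in $\fm R_\infty$.
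\end{thm}

\begin{proof}
Put $w=\EE\zz$, and let $w'\in\ker\partial^t$ be its image under duality. By Proposition \ref{prop:mu}, some entry $a$ of $w\cdot w'^{\,t}$ is non-zero modulo $\fm$. Let $b$ be the corresponding entry of $\adj\partial$. By \eqref{eq:matrix} and Theorem \ref{thm:unit}, the specializations of $a$ and $b$ at any wild member differ by a unit. In particular, $b$ is non-zero modulo $\fm$.

By Weierstrass preparation, $a$ and $b$ are units times distinguished polynomials over $\RR$. These polynomials agree modulo infinitely many height one primes of the Noetherian domain $\RR$, so they are equal. Thus $a/b\in R_\infty^\times$. Since $w\neq0$ and $b\neq0$, the matrix $\partial$ has corank one. As in \eqref{eq:matrix}, it follows that $w\cdot w'^{\,t}=(a/b)\adj\partial$.
\end{proof}

\begin{thm}\label{thm:main}
The modules $\HIw1$ and $\HIw2$ have rank one. The modules $\HIw2_\tors$ and $\HIw1/R_\infty\zz$ are finitely generated over $\RR$. For every height one prime $\fP$ of $R_\infty$,
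$$\len\left(\HIw2_\tors\right)_\fP=2\len\left(\HIw1/R_\infty\zz\right)_\fP.$$
\end{thm}

\begin{proof}
Write $C=C(R_\infty)$. Let $C_f$ be Nekov\'a\v{r}'s complex, with the unramified condition at the primes dividing $N$. Its cohomology is $\HIw{i}$. At these primes every local class in degree one is unramified.

Let $C_0$ be strict at each $\fl$ and unramified at each $\bar\fl$. The cone of $C_0\to C_f$ is the sum of the local groups $H^1$ at the $\fl$, placed in degree one. The cone of $C_0\to C$ is the sum of the local groups $H^2$ at the $\bar\fl$, placed in degree two. These groups are finitely generated over $\RR$. So $C_f$ and $C$ agree after localization at $\fm R_\infty$.

By Theorem \ref{thm:fitt}, after this localization $H^2$ is free of rank one and $H^1$ is free on $\zz$. This gives the ranks. It also shows that both torsion modules are killed by an element outside $\fm R_\infty$, hence are finitely generated over $\RR$.

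Let $\fP$ have height one. If $\fP\cap\RR\neq0$, then $\fP=(\fP\cap\RR)R_\infty\subset\fm R_\infty$, and both lengths are zero. Otherwise $S=(R_\infty)_\fP$ is a localization of the power series ring over the normalization of $\RR$, so it is a discrete valuation ring. Localize all complexes at $\fP$. Both cones then have length $\ord_S\EE$. For the class $\zz$, formula \eqref{eq:cone} gives
$$d(C_f)=d(C)+2\ord_S\EE.$$
The right side is zero by Theorem \ref{thm:fitt}.

Finally, $H^2(C_f)$ is a quotient by torsion of the $H^2$ of the complex which is strict at all primes dividing $N$. The dual of that complex is relaxed at those primes, so it has the same $H^1$ as $C_f$. Hence duality identifies $\Hom(H^2(C_f),S)$ with $H^1(C_f)$, and
$$d(C_f)=2\ind(\zz)-\len H^2(C_f)_\tors.$$
The theorem follows.
\end{proof}

\begin{thm}\label{thm:prim}
Assume in addition the hypotheses of \cite[Theorem A.1]{Buy}. Then some class of the Kolyvagin system $\pmb\kappa$ has non-zero image in $H^1(K,\Tb)$.
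\end{thm}

\begin{proof}
Take a wild member and a regular character $\alpha$ with $z_\alpha\neq0$. By \cite[Theorem A.2]{Buy}, the Tamagawa factors of this member are prime to $p$. Since $\alpha$ is residually trivial, all the $c_v$ vanish. By \textbf{H.stz}, all the $h_v$ and $e_v$ vanish. Thus $b_\alpha=0$, and Theorems \ref{thm:delta} and \ref{thm:unit} give $\len\Sha_\alpha=2\ind(z_\alpha)$. By Proposition \ref{prop:koly}, some $\kappa_n^{(1)}$ is non-zero.

In the proof of that proposition we may enlarge $\Omega$ so that it trivializes any given finite quotient of $\TT$, because the scalar of Lemma \ref{lem:basic}(i) can be chosen to act as a scalar on $\TT$. So we may take $n$ to be one of the indices of $\pmb\kappa$. The classes of $\pmb\kappa$ are, up to automorphisms, the Kolyvagin derivatives of Howard's classes \cite[\S4.3]{Buy}. The derivative of index $n$ reduces to a non-zero multiple of $\kappa_n^{(1)}$, after extension of the residue field.
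\end{proof}

\end{document}
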